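\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Thm}{Theorem}
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{lm}[Thm]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\G}{\Gamma}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}

\title[Eisenstein classes for noncongruence subgroups]{Eisenstein classes for noncongruence subgroups and Beilinson's Tate conjecture}
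\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
For any subgroup $\G$ of finite index in $\SL_2(\Z)$ and any weight $k\geq3$, we determine which residues at the cusps are attained by Galois invariant $\ell$-adic cohomology classes. They are exactly those coming from the congruence closure of $\G$. This decides when the Galois-theoretic form of the Manin--Drinfeld theorem holds in higher weight. We deduce the Tate conjecture of Beilinson and Jannsen, in all bidegrees, for the open Kuga--Sato varieties of all torsion-free subgroups of finite index. We also prove the conjecture for $K_2$ of the open elliptic surfaces $y^2=x^3+x^2+t^n$ with $n$ prime to $6$.
\end{abstract}

\maketitle

\section{{\bf Introduction}}

Let $\G$ be a torsion-free subgroup of finite index in $\SL_2(\Z)$. The curve $Y_\G=\G\backslash\h$ carries a universal elliptic curve $E_\G$, and both are defined over a number field $K\subset\C$. The fibre powers $E_\G^n$ over $Y_\G$ are the open Kuga--Sato varieties of $\G$. For any smooth variety $U$ over $K$ and any prime $\ell$, a conjecture of Beilinson and Jannsen \cite[5.19]{Jan90} predicts that the cycle class map
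\begin{align}\label{cycle}
H^i_\cM(U,\Q(r))\otimes\Ql\longrightarrow H^i(\ol U,\Ql(r))^{G_K}
\end{align}
is surjective. Here $H^i_\cM(U,\Q(r))=\mathrm{CH}^r(U,2r-i)\otimes\Q$ is motivic cohomology, a bar denotes base change to $\Qb\subset\C$, and $G_K$ is the absolute Galois group. For $U$ projective and $i=2r$, this is the Tate conjecture.

When $\G$ is a congruence subgroup, the classes needed on $E_\G^n$ are supplied by Beilinson's Eisenstein symbol \cite{Bei86}, which extends the theorem of Manin and Drinfeld \cite{Man72,Dri73} to all weights. The symbol is built from torsion sections, so it cannot separate cusps that no congruence condition separates. For a general $\G$, one must therefore either construct new motivic classes, or show that there are no new Galois invariant ones. We prove that in every weight $k\geq3$ there are none.

To state this precisely, call an element of a Galois representation a \emph{Tate class} if its stabilizer is open. For $k\geq3$, let $\cV_k=\Sym^{k-2}(V_\ell E_\G)(1)$, where $V_\ell$ is the rational Tate module, and let
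$$
B_k(\G)=\left\{\varphi:\G\backslash\SL_2(\Z)/\langle T\rangle\to\Ql\ :\ \varphi(-g)=(-1)^k\varphi(g)\right\},\qquad T=\begin{pmatrix}1&1\\0&1\end{pmatrix}.
$$
The dimension of $B_k(\G)$ is the number of cusps if $k$ is even, and the number of regular cusps if $k$ is odd. Taking residues at the cusps gives the classical exact sequence
\begin{align}\label{ES}
0\longrightarrow H^1_{\rm par}(\ol Y_\G,\cV_k)\longrightarrow H^1(\ol Y_\G,\cV_k)\xrightarrow{\ \Res\ }B_k(\G)\longrightarrow0,
\end{align}
whose outer terms correspond to the cusp forms and to the Eisenstein series of weight $k$. In its Galois-theoretic form, the Manin--Drinfeld theorem in weight $k$ says that \eqref{ES} splits for congruence subgroups. Let $\G^c$ be the smallest congruence subgroup containing $\G$.

\begin{Thm}\label{thm:1}
Let $\G<\SL_2(\Z)$ be torsion-free of finite index, let $k\geq3$, and let $\ell$ be any prime. Then $\Res$ maps the space of Tate classes in $H^1(\ol Y_\G,\cV_k)$ isomorphically onto $B_k(\G^c)$. In particular, \eqref{ES} splits over some number field if and only if $B_k(\G)=B_k(\G^c)$. For even $k$, this means that $\G$ and $\G^c$ have the same number of cusps.
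\end{Thm}

The same statement for a group with torsion, with $Y_\G$ read as a stack, follows by taking invariants under $\G/(\G\cap\G(3))$.

Weight 2 behaves quite differently. There, the Tate classes come from modular units, and noncongruence subgroups can have many of these. Consider the Fermat group $\Phi(N)$, the kernel of the natural map from the free group $\Lambda=\left\langle\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right),\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)\right\rangle$ onto $(\Z/N)^2$. Rohrlich \cite{Roh77} showed that the differences of its $3N$ cusps generate a finite group, so the weight 2 sequence splits. On the other hand, the abelian congruence quotients of $\Lambda$ involve only the primes 2 and 3, so that $\Phi(N)^c=\Lambda$ when $N$ is prime to 6. For such $N$ and every even $k\geq4$, Theorem~\ref{thm:1} says that the residues of Tate classes fill only 3 of the $3N$ available dimensions.

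\begin{Thm}\label{thm:2}
Let $\G<\SL_2(\Z)$ be torsion-free of finite index, and let $U=E_\G^n$ with $n\geq0$. Then the map \eqref{cycle} is surjective for all $i$, $r$ and $\ell$.
\end{Thm}

Few cases of the conjecture with $i<2r$ are known. Arapura and Kumar \cite{AK09} proved it for $i=r$ for products of curves, semiabelian varieties, and varieties dominated by products of curves. Closest to the present work are the papers of Asakura \cite{Asa05} and Asakura--Sato \cite{AS13} on the case $i=r=2$ for an elliptic surface with its singular fibres removed. They obtain upper bounds from $p$-adic congruences for Fourier coefficients at a prime of good reduction, and compute these bounds in explicit examples. In this way, Asakura showed that the image of $K_2$ under $d\log$ has rank 2 for the surface $y^2=x^3+x^2+t^n$ when $n\leq29$ is prime. Our method is not confined to modular families, and it treats infinitely many of these surfaces at once.

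\begin{Thm}\label{thm:3}
Let $n\geq1$ be prime to $6$, and let $U$ be the total space of the elliptic curve $y^2=x^3+x^2+t^n$ over $\mathbb A^1\setminus\{t(4+27t^n)=0\}$. For every $\ell$, the Tate classes in $H^2(\ol U,\Ql(2))$ form a space of dimension $2$, and \eqref{cycle} is surjective for $i=r=2$ over every number field.
\end{Thm}

The proofs start from an observation of Asakura \cite{Asa05}: on the Tate curve, a class of weight 3 determines a Kummer class $u$ whose cup product with the Tate parameter $q$ vanishes. He evaluates this relation at good primes with Kato's explicit reciprocity law. We evaluate it at the primes where cusps collide, and find that colliding cusps must have the same residue; see Proposition~\ref{prop}. A Tate class therefore gives rise to modular forms with bounded denominators, and these are congruence forms by the theorem of Calegari, Dimitrov and Tang \cite{CDT25}.

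\section{{\bf Residues of Tate classes}}\label{sec:residues}

In this section, $Y$ is any smooth, affine, geometrically connected curve over a number field $K$, and $E$ is an elliptic curve over $Y$ with nonconstant $j$-invariant. We fix $k\geq3$ and put $\cV_k=\Sym^{k-2}(V_\ell E)(1)$, a lisse sheaf of weight $-k$. The monodromy group of $E$ has finite index in $\SL_2(\Z)$, so $\cV_k$ is geometrically irreducible and $H^0(\ol Y,\cV_k)=0$. All Galois cohomology is continuous, and $\kappa(x)$ is the Kummer class of a unit $x$. We refer to \cite[Ch.~VII]{DR73} for the Tate curve.

\subsection{Branches, residues}

Let $E_q$ be the Tate curve over $\Z((q))$. Once $\ell$ is inverted, there is an exact sequence
$$
0\longrightarrow\Ql(1)\longrightarrow V_\ell E_q\longrightarrow\Ql\longrightarrow0
$$
with extension class $\kappa(q)$. Let $e_1$ span the subspace and let $e_0$ lift $1$. Since $(e_0+xe_1)^{k-2}$ is congruent to $e_0^{k-2}+(k-2)xe_0^{k-3}e_1$ modulo $e_1^2$, the sheaf $\Sym^{k-2}(V_\ell E_q)(1)$ has a quotient $W$ that fits in an exact sequence
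\begin{align}\label{W}
0\longrightarrow\Ql(2)\longrightarrow W\longrightarrow\Ql(1)\longrightarrow0
\end{align}
with extension class $(k-2)\kappa(q)$.

A \emph{branch} is a pair $b=(y,\iota)$, where $y$ is a point of $Y$ with values in the field of Puiseux series $\bigcup_N\Qb((q^{1/N}))$, and $\iota:y^*E\to E_q$ is an isomorphism. The point $y$ satisfies $j(y)=j(q)$, so it is centred at a pole of $j$ on the compactification of $\ol Y$, and it determines $\iota$ up to sign. Thus the set $\cB$ of branches has $2\deg(j)$ elements. We put $-b=(y,-\iota)$. We choose $N$ and enlarge $K$ so that all branches are defined over $K((q^{1/N}))$.

Let $\xi\in H^1(\ol Y,\cV_k)$. Pulling $\xi$ back along a branch $b$ and projecting to the quotient $\Ql(1)$ in \eqref{W}, we obtain an element of
$$
H^1\big(\Qb((q^{1/N})),\Ql(1)\big)=\Ql\cdot\kappa(q).
$$
Its coefficient is the \emph{residue} $\Res\xi(b)$. It does not depend on $N$, it is unchanged by the substitutions $q^{1/N}\mapsto\zeta q^{1/N}$ with $\zeta^N=1$, and it satisfies $\Res\xi(-b)=(-1)^k\Res\xi(b)$. These substitutions and the change of sign act transitively on the branches centred at a given pole.

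\begin{lm}\label{lm:injective}
A Tate class $\xi\in H^1(\ol Y,\cV_k)$ with $\Res\xi=0$ is zero.
\end{lm}

\begin{proof}
We check that $\xi$ vanishes on the inertia group of each puncture. We may replace this group by an open subgroup $I$, since restriction is injective. At a pole of $j$, take for $I$ the Galois group of $\Qb((q^{1/N}))$. It acts on $\cV_k$ by a single unipotent Jordan block, whose coinvariants are the quotient $\Ql(1)$. Hence $H^1(I,\cV_k)\cong H^1(I,\Ql(1))$, and the restriction of $\xi$ is given by its residue. At any other puncture, $E$ has potentially good reduction, with special fibre $E_0$, say. For $I$ small enough, we then have $H^1(I,\cV_k)=\Sym^{k-2}V_\ell E_0$. This is pure of weight $2-k\neq0$, so it has no nonzero Tate class.

It follows that $\xi$ lies in $H^1_{\rm par}(\ol Y,\cV_k)$. This space is pure of weight $1-k\neq0$ by \cite{Del80}, and so $\xi=0$.
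\end{proof}

\subsection{A reciprocity lemma}

Let $F$ be a field of characteristic zero. By Kummer theory, $H^1(F,\Z_\ell(1))=\varprojlim F^\times/(F^\times)^{\ell^\nu}$. Each discrete valuation $w$ of $F$ therefore extends to a linear map $w:H^1(F,\Ql(1))\to\Ql$.

\begin{lm}\label{lm:reciprocity}
Let $A$ be a complete noetherian normal local domain of dimension $2$, whose fraction field $F$ has characteristic zero. Let $q$ be a nonzero element of the maximal ideal, let $f\in A$ be a nonzero multiple of $\ell q$, and let $u\in H^1(A[1/f],\Ql(1))$. Suppose that
$$
u\cup\kappa(q)=0\quad\text{in }H^2(F,\Ql(2)).
$$
Then the ratio $w_\fp(u)/w_\fp(q)$ is the same for the valuations $w_\fp$ attached to all height one primes $\fp$ of $A$ containing $q$.
\end{lm}

The residue characteristic of $A$ is allowed to be $\ell$.

\begin{proof}
After multiplying $u$ by a power of $\ell$, we may assume that $u$ has coefficients in $\Z_\ell(1)$, and that the cup product vanishes in $H^2(F,\Z_\ell(2))$.

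By Lipman's theorem \cite{Lip78} and embedded resolution of curves, there is a proper birational morphism $X\to\Spec A$ such that $X$ is regular and the divisor of $f$ has simple normal crossings support. Let $Z\subset X$ be the zero locus of $q$. It contains the closed fibre, which is connected because $A$ is normal. By properness, every nonempty closed subset of $X$ meets the closed fibre. Hence $Z$ is connected. The morphism is an isomorphism over the height one primes of $A$, so each $w_\fp$ in the statement is the valuation attached to an irreducible component of $Z$. It is thus enough to prove that
\begin{align}\label{det}
w_1(u)w_2(q)=w_2(u)w_1(q)
\end{align}
whenever $w_1$ and $w_2$ are attached to two components $D_1\neq D_2$ of $Z$ that meet at a point $x$.

Let $t_1,t_2\in\cO_{X,x}$ be local equations for $D_1$ and $D_2$. They form a regular system of parameters, and no other component of the divisor of $f$ passes through $x$. Hence $\cO_{X,x}[1/f]=\cO_{X,x}[1/t_1t_2]$. This ring is factorial and contains $1/\ell$. For each $\nu\geq1$, the restriction of $u$ to it is therefore, modulo $\ell^\nu$, the Kummer class of a unit $u_\nu$. We write
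$$
u_\nu=\varepsilon\,t_1^{a_1}t_2^{a_2},\qquad q=\varepsilon'\,t_1^{b_1}t_2^{b_2},\qquad\varepsilon,\varepsilon'\in\cO_{X,x}^\times,
$$
so that $a_i\equiv w_i(u)\pmod{\ell^\nu}$ and $b_i=w_i(q)$.

By the Merkurjev--Suslin theorem \cite{MS82}, the Galois symbol $K_2(F)/\ell^\nu\to H^2(F,\mu_{\ell^\nu}^{\otimes2})$ is injective. Hence $\{u_\nu,q\}$ is divisible by $\ell^\nu$ in $K_2(F)$. Its tame symbol along $D_1$ is the restriction of $\pm u_\nu^{b_1}q^{-a_1}$ to $D_1$, a function of order $a_2b_1-a_1b_2$ at $x$. This integer is therefore divisible by $\ell^\nu$. Letting $\nu\to\infty$ gives \eqref{det}.
\end{proof}

\subsection{Conjugate branches}

Let $v$ be a finite place of $K$ above a prime $p$, and let $\cO_v$ be the ring of integers of $K_v$. Let $L_v$ be the fraction field of $\cO_v[[q]]$, regarded as a subfield of $K_v((q^{1/N}))$. The pairs $(y,\iota)$ are the points of a finite \'etale $L_v$-scheme $Z_v$, which is a double cover of the fibre of $j$ above $j(q)$. All its geometric points are defined over $K_v((q^{1/N}))$, and they form the set $\cB$. We say that two branches are \emph{$v$-conjugate} if they lie above the same closed point of $Z_v$, that is, if they are Galois conjugate over $L_v$.

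Since $L_v$ is much smaller than $K_v((q))$, branches centred at distinct $K$-rational poles of $j$ may well be $v$-conjugate. This is the sense in which cusps collide at $v$.

\begin{prop}\label{prop}
Let $k\geq3$ and let $\xi\in H^1(\ol Y,\cV_k)^{G_K}$. If two branches $b$ and $b'$ are $v$-conjugate for some finite place $v$, then $\Res\xi(b)=\Res\xi(b')$.
\end{prop}

\begin{proof}
Since $H^0(\ol Y,\cV_k)=0$, the inflation-restriction sequence shows that $\xi$ comes from a class $\tilde\xi\in H^1(Y,\cV_k)$.

Let $F$ be the residue field of the closed point of $Z_v$ below $b$ and $b'$, and let $A$ be the integral closure of $\cO_v[[q]]$ in $F$. Then $A$ is a normal domain that is finite over $\cO_v[[q]]$, so it is complete and local of dimension 2. The tautological pair $(y,\iota)$ over $F$ extends to $A[1/f]$ for some nonzero multiple $f$ of $\ell q$. Using $\iota$, we project $y^*\tilde\xi$ first to $W$ and then to $\Ql(1)$, and obtain a class $u\in H^1(A[1/f],\Ql(1))$. As $u$ lifts to $W$, it is killed by the connecting map of \eqref{W}. In other words,
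\begin{align}\label{cup}
(k-2)\,u\cup\kappa(q)=0\quad\text{in }H^2(F,\Ql(2)).
\end{align}
Since $k\neq2$, Lemma~\ref{lm:reciprocity} applies to $u$.

The branch $b$ is given by an $L_v$-embedding $F\to K_v((q^{1/N}))$. Let $w$ be the restriction to $F$ of the $q$-adic valuation. It is nonnegative on $A$, positive on $q$, and zero on $p$. Its centre is therefore a height one prime $\fp$ containing $q$, and $w$ is a multiple of $w_\fp$. Now the image of $u$ over $K_v((q^{1/N}))$ and the class defining $\Res\xi(b)$ over $\Qb((q^{1/N}))$ both come from the projection of $b^*\tilde\xi$ over $K((q^{1/N}))$. Extension of constants does not change the $q$-adic valuation, so
$$
\Res\xi(b)=\frac{w(u)}{w(q)}=\frac{w_\fp(u)}{w_\fp(q)}.
$$
The same formula holds for $b'$, possibly with a different prime, and Lemma~\ref{lm:reciprocity} shows that the two values agree.
\end{proof}

\section{{\bf Proof of Theorem 1}}\label{sec:proof1}

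We now take $Y=Y_\G$ and $E=E_\G$. Let $g=\left(\begin{smallmatrix}*&*\\c&d\end{smallmatrix}\right)\in\SL_2(\Z)$ and $q=e^{2\pi i\tau}$. The map $\tau\mapsto g\tau$, together with the isomorphism
$$
\C/(\Z+\Z g\tau)\longrightarrow\C/(\Z+\Z\tau)\cong\C^\times/q^\Z,\qquad z\mapsto(c\tau+d)z,
$$
defines a branch $b_g$. This identifies $\cB$ with $\G\backslash\SL_2(\Z)$. We have $b_{-g}=-b_g$, and right multiplication by $T$ corresponds to $q^{1/N}\mapsto e^{2\pi i/N}q^{1/N}$. Hence $\Res$ takes values in $B_k(\G)$, and it is the map in \eqref{ES}. By Lemma~\ref{lm:injective}, it is injective on Tate classes.

To determine the image, we use the following two theorems. For $m\geq0$, the group $\{\pm1\}^m\rtimes S_m$ acts on $E^m$. Let $\epsilon$ be its character given by the product on $\{\pm1\}^m$ and by the sign on $S_m$. Recall from \cite{Sch90} that the Leray spectral sequence identifies $H^1(\ol Y,\cV_k)$ with the $\epsilon$-part of $H^{k-1}(\ol E^{k-2},\Ql(k-1))$. We call a cohomology class \emph{motivic} if it is a $\Ql$-linear combination of cycle classes of elements of motivic cohomology over $\Qb$. Motivic classes are Tate classes.

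\begin{enumerate}
\item[(A)] \emph{The Eisenstein symbol} (\cite[\S3]{Bei86}; see \cite{HK99} for the $\ell$-adic realization). For $M\geq3$ and $k\geq3$, every element of $B_k(\G(M))$ is the residue of a motivic class in $H^1(\ol Y_{\G(M)},\cV_k)$.
\item[(B)] \emph{Unbounded denominators} (the main theorem of \cite{CDT25}, with its extension to number fields given there). Let $S$ be a modular form of integral weight for a subgroup of finite index in $\SL_2(\Z)$, holomorphic on $\h$ and meromorphic at the cusps. If its expansion at $\infty$ lies in $\cO_K[[q]]$ for a number field $K$, then $S$ is modular for a congruence subgroup.
\end{enumerate}
Multiplying by a power of the discriminant $\Delta$, we see that (B) also applies to expansions in $\cO_K((q))$.

Let $\omega$ be the Hodge bundle on $Y$. We regard a section $h\in H^0(\ol Y,\omega^k)$ as a modular form of weight $k$ for $\G$, holomorphic on $\h$ and meromorphic at the cusps. Its value $h(b_g)$ at the branch $b_g$, taken with respect to the canonical differential of $E_q$, is the $q$-expansion of $h|_kg$. For any function $a:\G\backslash\SL_2(\Z)\to\C$, we set
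$$
S_{a,h}=\sum_{g\in\G\backslash\SL_2(\Z)}a(g)\,h|_kg.
$$
This is a modular form of weight $k$ for the normal core of $\G$.

\begin{lm}\label{lm:bounded}
Let $\xi\in H^1(\ol Y,\cV_k)$ be a Tate class, let $\lambda:\Ql\to\Q$ be a $\Q$-linear map, and put $a=\lambda\circ\Res\xi$. Then for every $h\in H^0(\ol Y,\omega^k)$, the form $S_{a,h}$ is modular for a congruence subgroup.
\end{lm}

\begin{proof}
Enlarge $K$ so that $\xi$ is $G_K$-invariant and $h$ is defined over $K$. Then $S_{a,h}\in K((q^{1/N}))$. Let $v$ be a finite place of $K$ above $p$. By Proposition~\ref{prop}, the function $a$ takes a single value $a_z$ on the branches above each closed point $z$ of $Z_v$. Writing $F_z$ for the residue field of $z$, we get
\begin{align}\label{trace}
S_{a,h}=\sum_{z\in Z_v}a_z\,\mathrm{Tr}_{F_z/L_v}\big(h(z)\big).
\end{align}

The function $h^{12}\Delta^{-k}$ is regular on $Y$, and $j:Y\to\mathbb A^1$ is finite. Hence $h^{12}\Delta^{-k}$ satisfies a monic equation over $\cO_K[1/D][j]$ for some integer $D\geq1$, independent of $v$. We choose $D$ so that, in addition, $a$ takes values in $\Z[1/D]$. The ring
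$$
R_v=\cO_v[[q]][1/Dq]
$$
is normal with fraction field $L_v$. It contains $j(q)$ and $\Delta(q)^{\pm1}$, so each $h(z)$ is integral over $R_v$. By \eqref{trace}, we conclude that $S_{a,h}\in R_v$.

Thus $S_{a,h}$ lies in $K((q))$, its coefficients are $v$-adically bounded for every $v$, and they are $v$-integral when $v\nmid D$. A nonzero integer multiple of $S_{a,h}$ therefore lies in $\cO_K((q))$, and (B) applies.
\end{proof}

Keep $\xi$, $\lambda$ and $a$ as in the lemma. Choose $\tau_0\in\h$ with stabilizer $\{\pm1\}$ in $\SL_2(\Z)$, and let $g_1,\dots,g_s$ represent $\pm\G\backslash\SL_2(\Z)$. The points $g_\alpha\tau_0$ are distinct on the affine curve $Y(\C)$, so sections of $\omega^k$ over $\C$ take arbitrary values at them. These sections are spanned by the ones defined over $\Qb$. Hence there are $h_1,\dots,h_s\in H^0(\ol Y,\omega^k)$ such that the matrix $\big((h_\beta|_kg_\alpha)(\tau_0)\big)$ is invertible. If $a'$ is any function on $\G\backslash\SL_2(\Z)$ with $a'(-g)=(-1)^ka'(g)$, then
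$$
S_{a',h_\beta}(\tau_0)=2\sum_{\alpha=1}^sa'(g_\alpha)\,(h_\beta|_kg_\alpha)(\tau_0),
$$
and so $a'$ is determined by the $s$ forms $S_{a',h_\beta}$.

By Lemma~\ref{lm:bounded}, some principal congruence subgroup $\G(M)$ fixes all of the $S_{a,h_\beta}$. For $\gamma\in\SL_2(\Z)$, we have $S_{a,h}|_k\gamma=S_{a',h}$ with $a'(g)=a(g\gamma^{-1})$. It follows that $a$ is right $\G(M)$-invariant. As $\G(M)$ is normal, $a$ is then left invariant under $\G\cdot\G(M)$, which contains $\G^c$. This holds for every $\lambda$, and therefore $\Res\xi\in B_k(\G^c)$.

Conversely, let $\varphi\in B_k(\G^c)$, and choose $M\geq3$ with $\G(M)\subset\G^c$. By (A), $\varphi$ is the residue of a motivic class on $Y_{\G(M)}$. Let $\xi'$ be the pullback of this class to $Y_{\G'}$, where $\G'=\G\cap\G(M)$. Let $\xi$ be the pushforward of $\xi'$ along the finite \'etale map $E^{k-2}_{\G'}\to E^{k-2}_\G$, divided by the degree $[\G:\G']$. Then $\xi$ is motivic, and its pullback to $Y_{\G'}$ is the average of $\xi'$ under $\G/\G'$. Since $\varphi$ is $\G$-invariant, $\Res\xi=\varphi$.

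This completes the proof of Theorem~\ref{thm:1}. The argument also shows that
\begin{align}\label{motivic}
\text{for $k\geq3$, every Tate class in $H^1(\ol Y_\G,\cV_k)$ is motivic.}
\end{align}

\section{{\bf Proof of Theorem 2}}\label{sec:proof2}

It suffices to show that every Tate class in $H^i(\ol U,\Ql(r))$ is motivic. Indeed, a $G_K$-invariant motivic class comes from some finite Galois extension $K'/K$. Applying the norm from $K'$ to $K$ and dividing by the degree, we see that it lies in the image of \eqref{cycle}.

We keep the notation $Y=Y_\G$ and $E=E_\G$. Let $\cH=V_\ell E(-1)$ be the relative $H^1$ of $E$ over $Y$, so that $\cV_{m+2}=(\Sym^m\cH)(m+1)$.

\begin{lm}\label{lm:twists}
For all $m\geq0$ and $e\in\Z$, every Tate class in
$$
H^1(\ol Y,\Sym^m\cH)(e)\subset H^{m+1}(\ol E^m,\Ql(e))
$$
is motivic.
\end{lm}

\begin{proof}
The space $H^1(\ol Y,\Sym^m\cH)$ is the $\epsilon$-part of $H^{m+1}(\ol E^m,\Ql)$. On the corresponding part of de Rham cohomology, the Hodge filtration has nonzero graded pieces only in degrees $0$ and $m+1$. This is the Hodge-theoretic form of the Eichler--Shimura isomorphism, and it holds for every subgroup of finite index \cite{Zuc79}. By the functorial de Rham comparison theorem for open varieties \cite{Bei12}, applied at a place above $\ell$, a nonzero Tate class can exist only if $e=0$ or $e=m+1$. The case $e=0$ is excluded because $E^m$ is smooth, so that its $H^{m+1}$ has weights at least $m+1$ \cite{Del80}.

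Let then $e=m+1$. For $m\geq1$, the assertion is \eqref{motivic}. For $m=0$ it is classical, and we recall the argument. Enlarge $K$ so that the given class is invariant and the cusps are rational. Let $J$ be the Jacobian of the compactification of $Y$, and let $C$ be the group of divisors of degree zero supported on the cusps. In the exact sequence
$$
0\longrightarrow V_\ell J\longrightarrow H^1(\ol Y,\Ql(1))\longrightarrow C\otimes\Ql\longrightarrow0,
$$
the first term has no invariants. The connecting map is the natural map $C\otimes\Ql\to J(K)\otimes\Ql$ followed by the Kummer map to $H^1(K,V_\ell J)$, and the latter is injective by the Mordell--Weil theorem. Hence the invariants of the middle term are spanned by the Kummer classes of units of $Y$.
\end{proof}

Let $\cR^s$ be the $s$-th direct image of $\Ql$ under $U=E^n\to Y$. For a subset $I\subset\{1,\dots,n\}$, let $p_I:U\to E^{|I|}$ be the projection, and let $\cH_\alpha$ be the copy of $\cH$ coming from the $\alpha$-th factor. We consider the divisor classes
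$$
\theta_\alpha=[x_\alpha=0],\qquad\theta_{\alpha\beta}=[x_\alpha=x_\beta]-\theta_\alpha-\theta_\beta\quad(\alpha\neq\beta)
$$
on $U$. On the fibres, and up to a Tate twist, $\theta_\alpha$ spans the $H^2$ of the $\alpha$-th factor, and $\theta_{\alpha\beta}$ spans the line of antisymmetric tensors in $\cH_\alpha\otimes\cH_\beta$. The kernel of symmetrization on a tensor power is spanned by the tensors that are antisymmetric in some pair of indices. Therefore
$$
\bigotimes_{\alpha\in I}\cH_\alpha=p_I^*\Sym^{|I|}\cH+\sum_{\substack{\alpha,\beta\in I\\ \alpha<\beta}}\theta_{\alpha\beta}\cup\bigotimes_{\delta\in I\setminus\{\alpha,\beta\}}\cH_\delta,
$$
where we have omitted the twist. By the K\"unneth formula and induction on $|I|$, the sheaf $\cR^s$ is the sum of the images of the maps
\begin{align}\label{summand}
(\Sym^m\cH)(-d)\longrightarrow\cR^s,\qquad x\mapsto\theta\cup p_I^*x,
\end{align}
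where $m=|I|$, $\theta$ is a product of $d$ of the above divisor classes, and $s=m+2d$. These maps are defined over $K$, and their sources are irreducible. Hence $\cR^s$ is the direct sum of a subfamily of them.

Since $Y$ is an affine curve, the Leray spectral sequence reduces to
$$
0\longrightarrow H^1(\ol Y,\cR^{i-1})(r)\longrightarrow H^i(\ol U,\Ql(r))\longrightarrow H^0(\ol Y,\cR^i)(r)\longrightarrow0.
$$
Let $\eta$ be a Tate class in the middle term. Only the summands with $m=0$ contribute to the last term. Thus the image of $\eta$ there is zero unless $i=2r$, in which case it is the image of a polynomial in divisor classes. After subtracting this motivic class, we may assume that $\eta\in H^1(\ol Y,\cR^{i-1})(r)$. By the decomposition \eqref{summand} and the compatibility of the Leray spectral sequence with pullbacks and cup products, $\eta$ is a sum of classes $\theta\cup p_I^*\xi$, where $\xi$ is a Tate class in $H^1(\ol Y,\Sym^m\cH)(r-d)$. Each $\xi$ is motivic by Lemma~\ref{lm:twists}, and hence so is $\eta$. Theorem~\ref{thm:2} follows.

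\section{{\bf Proof of Theorem 3}}\label{sec:proof3}

Let $Y=\mathbb A^1\setminus\{t(4+27t^n)=0\}$. By the Leray spectral sequence, $H^2(\ol U,\Ql(2))$ is an extension of $\Ql(1)$ by $H^1(\ol Y,\cV_3)$, so all its Tate classes lie in $H^1(\ol Y,\cV_3)$. Let $\xi$ be such a class. We enlarge $K$ so that $\xi$ is $G_K$-invariant, $K$ contains the $n$-th roots of unity, and the conventions of Section~\ref{sec:residues} are in force.

The $j$-invariant of the family is
$$
j=\frac{432}{s(1-s)},\qquad s=-\frac{27}{4}t^n.
$$
Its poles are $t=0$ and the $n$ solutions $t=\alpha$ of $\alpha^n=-4/27$. On a branch centred at $\alpha$, we have $t=\alpha\,s(q)^{1/n}$, where
$$
s(q)=1-432q+\cdots\in\Z[[q]]
$$
is the solution of $s(1-s)=432/j(q)$ with constant term 1.

Let $p$ be a prime dividing $n$, let $p^e$ be the exact power of $p$ in $n$, and let $v$ be a place of $K$ above $p$. If $s(q)$ were a $p$-th power in $L_v$, it would be one in the normal ring $\cO_v[[q]]$, and its coefficient of $q$ would vanish modulo $v$. This is impossible, as $p\nmid432$. By Kummer theory, the Galois group of $L_v(s(q)^{1/n})$ over $L_v$ contains $\mu_{p^e}$. Hence for every $\zeta\in\mu_{p^e}$, a branch centred at $\alpha$ is $v$-conjugate to a branch centred at $\zeta\alpha$.

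By Proposition~\ref{prop}, if $\Res\xi$ vanishes at $\alpha$, then it vanishes at $\zeta\alpha$. Letting $p$ run through the prime divisors of $n$, we see that if $\Res\xi$ vanishes at one of the poles $\alpha$, then it vanishes at all of them. By Lemma~\ref{lm:injective}, a Tate class is therefore determined by two residues, one at $t=0$ and one at a fixed $\alpha$. The space of Tate classes thus has dimension at most 2.

For the lower bound, put $x_1=x+2/3$ and consider the two symbols of \cite{Asa05},
$$
\sigma_0=\left\{\frac{y-x}{y+x},\,-\frac{t^n}{x^3}\right\},\qquad
\sigma_1=\left\{\frac{\sqrt{-1}\,y-x_1}{\sqrt{-1}\,y+x_1},\,-\frac{t^n+4/27}{x_1^3}\right\}.
$$
The identities $y^2-x^2=x^3+t^n$ and $y^2+x_1^2=x_1^3+t^n+4/27$ show that, in each symbol, either entry equals 1 along the zeros and poles of the other on $U$. Hence $\sigma_0$ and $\sigma_1$ lie in $H^0(\ol U,\mathcal K_2)\otimes\Q=H^2_\cM(\ol U,\Q(2))$.

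The smooth locus of each nodal Weierstrass fibre is a copy of $\mathbb G_m$. Along the fibre at $t=0$, the tame symbol of $\sigma_0$ is the $n$-th power of a coordinate on $\mathbb G_m$, and that of $\sigma_1$ is trivial. Along the fibre at $t=\alpha$, the tame symbol of $\sigma_1$ is a coordinate, and that of $\sigma_0$ is trivial. The \'etale residue of a symbol along a divisor is the Kummer class of its tame symbol, so the classes of $\sigma_0$ and $\sigma_1$ in $H^2(\ol U,\Ql(2))$ are linearly independent. They therefore span the space of Tate classes, and the norm argument at the start of Section~\ref{sec:proof2} completes the proof of Theorem~\ref{thm:3}.

\medskip

Our argument does not reach the Hodge-theoretic counterpart of Theorem~\ref{thm:1}. Combined with Theorem~\ref{thm:1}, Beilinson's Hodge conjecture for $E_\G^{k-2}$ (see \cite[5.20]{Jan90}) predicts that an Eisenstein series of weight $k\geq3$ has a rational cohomology class only if it is a congruence form. It would be interesting to prove this irrationality statement, even for the Fermat groups.

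\begin{thebibliography}{CDT25}

\bibitem[AK09]{AK09}
D.~Arapura and M.~Kumar.
Beilinson--Tate cycles on semiabelian varieties.
arXiv:0909.2670, 2009.

\bibitem[AS13]{AS13}
M.~Asakura and K.~Sato.
Syntomic cohomology and Beilinson's Tate conjecture for $K_2$.
{\em J. Algebraic Geom.}, 22:481--547, 2013.

\bibitem[Asa05]{Asa05}
M.~Asakura.
On dlog image of $K_2$ of elliptic surface minus singular fibers.
arXiv:math/0511190, 2005.

\bibitem[Bei86]{Bei86}
A.~Beilinson.
Higher regulators of modular curves.
In {\em Applications of algebraic $K$-theory to algebraic geometry and number theory, Part I}, Contemp. Math. 55, pages 1--34. Amer. Math. Soc., 1986.

\bibitem[Bei12]{Bei12}
A.~Beilinson.
$p$-adic periods and derived de Rham cohomology.
{\em J. Amer. Math. Soc.}, 25:715--738, 2012.

\bibitem[CDT25]{CDT25}
F.~Calegari, V.~Dimitrov, and Y.~Tang.
The unbounded denominators conjecture.
{\em J. Amer. Math. Soc.}, 38:627--702, 2025.

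\bibitem[Del80]{Del80}
P.~Deligne.
La conjecture de Weil. II.
{\em Publ. Math. IH\'ES}, 52:137--252, 1980.

\bibitem[DR73]{DR73}
P.~Deligne and M.~Rapoport.
Les sch\'emas de modules de courbes elliptiques.
In {\em Modular functions of one variable II}, Lecture Notes in Math. 349, pages 143--316. Springer, 1973.

\bibitem[Dri73]{Dri73}
V.~G. Drinfeld.
Two theorems on modular curves.
{\em Funct. Anal. Appl.}, 7:155--156, 1973.

\bibitem[HK99]{HK99}
A.~Huber and G.~Kings.
Degeneration of $\ell$-adic Eisenstein classes and of the elliptic polylog.
{\em Invent. Math.}, 135:545--594, 1999.

\bibitem[Jan90]{Jan90}
U.~Jannsen.
{\em Mixed motives and algebraic $K$-theory}.
Lecture Notes in Math. 1400. Springer, 1990.

\bibitem[Lip78]{Lip78}
J.~Lipman.
Desingularization of two-dimensional schemes.
{\em Ann. of Math.}, 107:151--207, 1978.

\bibitem[Man72]{Man72}
Yu.~I. Manin.
Parabolic points and zeta functions of modular curves.
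{\em Izv. Akad. Nauk SSSR Ser. Mat.}, 36:19--66, 1972.

\bibitem[MS82]{MS82}
A.~S. Merkurjev and A.~A. Suslin.
$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism.
{\em Izv. Akad. Nauk SSSR Ser. Mat.}, 46:1011--1046, 1982.

\bibitem[Roh77]{Roh77}
D.~E. Rohrlich.
Points at infinity on the Fermat curves.
{\em Invent. Math.}, 39:95--127, 1977.

\bibitem[Sch90]{Sch90}
A.~J. Scholl.
Motives for modular forms.
{\em Invent. Math.}, 100:419--430, 1990.

\bibitem[Zuc79]{Zuc79}
S.~Zucker.
Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric.
{\em Ann. of Math.}, 109:415--476, 1979.

\end{thebibliography}

\end{document}
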